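\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\on}{\text{ on }}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotics of the gap probability]{Exact asymptotics of the gap probability for the cardinal sine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
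We consider the real zeros of a series of cardinal sine functions with independent standard Gaussian coefficients. The probability that an interval of length $t$ contains no zero is known to be $e^{-\theta t+o(t)}$ for some $\theta>0$. We show that it is asymptotic to a constant multiple of $t^{-\theta^2/\pi^2}e^{-\theta t}$, with a relative error that decays like a power of $t$.
\end{abstract}

\maketitle

\section{Introduction}

Let $a_n$ be independent standard real Gaussian variables, and put
\[
f(z)=\sum_{n\in\Z}a_n\sinc(z-n),\qquad \sinc z=\frac{\sin\pi z}{\pi z}.
\]
Almost surely $f$ is an entire function, and we write $Z(f)$ for its zero set. On $\R$ it is the stationary Gaussian process with covariance $\sinc$, and its real zeros form a stationary point process of intensity $1/\sqrt3$. This paper is about the probability that a long interval contains none of these points. For an interval of length $t$ the probability is $2P(t)$, where
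\[
P(t)=\P(f>0\on[0,t]).
\]

Antezana, Buckley, Marzo and Olsen \cite{ABMO} proved that $P(t)$ lies between two decaying exponentials. Feldheim, Feldheim and Mukherjee \cite[Theorem 1]{FFM} showed that the limit
\begin{equation}\label{theta}
\theta=-\lim_{t\to\infty}\frac{\log P(t)}{t}
\end{equation}
exists and is finite. Since $f(n)=a_n$, we have $\theta\ge\log2$. Our result determines the factor $e^{o(t)}$ that \eqref{theta} leaves open.

\begin{theorem}\label{main}
Let $f$ be as above and let $\theta$ be given by \eqref{theta}. There is a constant $C_0\in(0,\infty)$ such that, as $r\to\infty$,
\[
\P\big(\#(Z(f)\cap(-r,r))=0\big)=C_0\,r^{-\theta^2/\pi^2}e^{-2\theta r}\big(1+O(r^{-1/2000})\big).
\]
\end{theorem}

\begin{remark}
In particular, the lower bound $e^{-cr}$ holds for large $r$ exactly when $c>2\theta$. We do not obtain closed expressions for $\theta$ or $C_0$, and the exponent $1/2000$ has not been optimised.
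\end{remark}

\begin{remark}
The function $P$ is convex (see \cite[Section 2]{FM}). Comparing $P'$ with difference quotients, we get $-P'(t)\sim\theta P(t)$. The probability that a typical spacing between consecutive real zeros exceeds $t$ equals $-2\sqrt3P'(t)$, so it too is asymptotic to a multiple of $t^{-\theta^2/\pi^2}e^{-\theta t}$.
\end{remark}

The bounds of \cite{ABMO} were extended to large classes of stationary processes in \cite{FF,FFN}. To our knowledge \eqref{theta} was the most precise statement available for $f$. Feng and Muirhead \cite{FM} point out the general lack of asymptotics with relative error $o(1)$ for gap probabilities of smooth stationary processes. Finer results are known for the covariance $1/\cosh$, where the zeros are Pfaffian \cite{PS,FTZ}, but no such structure is known for the real zeros of $f$.

The form of Theorem \ref{main} is suggested by the Fisher--Hartwig asymptotics of the sine kernel determinant. By a theorem of Basor and Widom \cite{BW}, for $m>0$,
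\[
\E\exp\Big(-\frac m2\int_0^tf^2\Big)\sim C_m\,t^{-\vartheta^2/\pi^2}e^{-\vartheta t},\qquad \vartheta=\tfrac12\log(1+m).
\]
The power of $t$ comes from the jumps of the spectral density at $\pm\pi$. We show that the same relation between the two exponents holds for the constraint $f>0$, where there is no determinant to compute.

Several ingredients of the proof come from elsewhere. Lemma \ref{shift} is a variant of the level continuity and smoothing lemmas of \cite{FFM}. Lemma \ref{decay} combines the covariance formula of Helffer and Sj\"ostrand \cite{HS} with the weights of Combes and Thomas \cite{CT}. The kernel \eqref{Kb} is the finite temperature sine kernel; see for instance \cite{J}. Peres and Vir\'ag \cite{PV} used the fact that prescribing zeros of a Gaussian function with Szeg\H{o} covariance multiplies it by a Blaschke product. The sum over zeros in Lemma \ref{variance} was suggested by the fermionic description of the $\beta\gamma$ system in \cite{FMS}.

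\section{Proof of Theorem \ref{main}}

The plan is as follows. We embed $f=f_0$ in a family $f_b$ by smoothing the jumps of the spectral density at scale $b$. When $b$ is somewhat larger than $1/t$, correlations decay quickly even after conditioning on positivity. It follows that $\log\P(f_b>0\on[0,t])$ is almost an affine function of $t$.

We then follow this quantity as $b$ decreases to $0$. Its derivative in $b$ is determined by the conditional variance of a Gaussian analytic function $\psi$, which carries the frequencies of $f_b$ near $\pm\pi$. We compute that variance from the zeros of $\psi$. The key point is that forcing $\psi$ to vanish somewhere amounts to a change of variable on the real line, and this affects the positivity of $f_b$ only through the length of the interval.

\subsection{Preliminaries}

Throughout, $T$ is large and
\[
0\le b\le b_T=200\,\frac{\log T}{T},\qquad \ell=T^{1/1000}.
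\]
Constants do not depend on $T$ or $b$. The letter $L$ stands for $C\log^CT$, where $C$ may change from line to line. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. An event is \emph{rare} if its probability is $O(\exp(-T^{1.1}))$. All Gaussian variables are centred, and a process has spectral density $\rho$ if its covariance is $\frac1{2\pi}\int e^{ix\xi}\rho(\xi)\,d\xi$.

For $b>0$ put
\[
H=\frac{\pi}{2b},\qquad n(\eta)=\frac1{1+e^{-2H\eta}},
\]
and let $f_b$ be the stationary Gaussian process with spectral density $n(\pi-|\xi|)$. We set $f_0=f$ and write
\[
P_b(t)=\P(f_b>0\on[0,t]),\qquad F_b=-\log P_b.
\]
The Szeg\H{o} kernel of the strip $\St=\{0<\Im z<H\}$ is
\begin{equation}\label{szego}
S(z,w)=\frac1{2\pi}\int e^{i\eta(z-\bar w)}n(\eta)\,d\eta=\frac{ib}{2\pi\sinh b(z-\bar w)}.
\end{equation}
Up to a negligible error, the covariance of $f_b$ is
\begin{equation}\label{Kb}
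K_b(x)=\frac{b\sin\pi x}{\pi\sinh bx},\qquad \widehat K_b(\xi)=n(\xi+\pi)-n(\xi-\pi)=\frac{\sinh2\pi H}{\cosh2\pi H+\cosh2H\xi}.
\end{equation}

We use two routine facts about Gaussian processes $g$ on intervals of length $O(T)$ whose first three derivatives have bounded variance.
\begin{itemize}
\item[(G1)] Off a rare event, $|g'|$ and $|g''|$ are at most $T$. Suprema can therefore be estimated by a union bound over a grid of mesh $T^{-12}$. In particular, if $\Var g(x)\le s^2$ for all $x$, then $\sup|g|\le T^{0.56}s+T^{-10}$ off a rare event.
\item[(G2)] Two such processes whose covariances differ by a negligible amount can be coupled so that they differ by at most $T^{-9}$ off a rare event. The same holds if a bounded number of further Gaussian variables is adjoined to each.
\end{itemize}
For (G2), apply the square roots of the two covariance matrices on the grid to the same standard Gaussian vector, and use $\|M_1^{1/2}-M_2^{1/2}\|\le\|M_1-M_2\|^{1/2}$.

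Let $\A h(x)=\frac12(h(x)+h(x+1))$. This operator almost annihilates functions with frequencies near $\pm\pi$, since
\begin{equation}\label{average}
\A(e^{\pm i\pi x}\varphi)=\tfrac12e^{\pm i\pi x}\big(\varphi(x)-\varphi(x+1)\big).
\end{equation}
If $X$ is a real variable, jointly Gaussian with a process $g$, we write $h_X(x)=\E[Xg(x)]$.

\begin{lemma}\label{shift}
Let $g$ be a stationary Gaussian process whose spectral density satisfies $\frac121_{[-1,1]}\le\rho\le Ce^{-|\xi|}$. Let $I$ be an interval of length $t\le10T$, and put $p(t)=\P(g>0\on I)$.
\begin{itemize}
\item[(a)] We have $p(t)\ge e^{-CT}$, and $\P(g>\delta\on I)=p(t)e^{O(|\delta|T)}$ for $|\delta|\le1$.
\item[(b)] For every continuous function $h$ and every integer $0\le k<t$,
\[
\E[e^X;\,g+h>0\on I]\le p(t-k)\exp\Big(\tfrac12\E X^2+CT\sup_I|\A^k(h+h_X)|\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Lambda(h)=-\log\P(g+h>0\on I)$. The Cameron--Martin formula and H\"older's inequality, with the best exponent, give
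\[
\big|\Lambda(h)^{1/2}-\Lambda(0)^{1/2}\big|\le\|h\|_{CM}/\sqrt2,
\]
where $\|\cdot\|_{CM}$ is the Cameron--Martin norm. For $x_0\in I$, the function $h_0(x)=2\sinc((x-x_0)/100T)$ is at least $1$ on $I$, and $\|h_0\|_{CM}^2\le CT$.

Choose a constant $M$ with $\P(\sup_{[0,1]}|g|<M)\ge\frac12$. The Gaussian correlation inequality \cite{R} says that symmetric convex events are positively correlated, so $\P(\sup_I|g|<M)\ge2^{-t-1}$. Hence $\Lambda(Mh_0)\le CT$, and then $\Lambda(0)\le CT$. Taking $h=\pm\delta h_0$ completes the proof of (a).

In (b), the Cameron--Martin formula reduces matters to $X=0$. Let $I^-$ be $I$ with its last $k$ units removed. By stationarity,
\[
\P(g+h>0\on I)\le\P(g+h(\cdot+j)>0\on I^-),\qquad j=0,\dots,k.
\]
By Pr\'ekopa's theorem, the right side is a log-concave function of the shift $h(\cdot+j)$. So the left side is at most $\P(g+\A^kh>0\on I^-)$, and (a) applies.
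\end{proof}

By (a), rare events can be discarded when we estimate $P_b$.

\begin{lemma}\label{rough}
For $T\le t\le10T$ we have $F_b(t)=F_0(t)+O(L)$ and $F_0(t)-F_0(t-1)\le L$.
\end{lemma}

\begin{proof}
Let $\epsilon=\log^3T/T$. Up to a negligible error, the covariance of $f_b$ is that of a sum $g_1+g_2$ of independent processes, where
\[
g_1(x)=\sqrt{1-\epsilon}\,f((1-\epsilon)x),\qquad g_2(x)=\Re(e^{i\pi x}\varphi(x)).
\]
Here $\varphi$ is a stationary complex Gaussian process with bounded spectral density supported in $[-\pi\epsilon,\pi\epsilon]$.

The $j$th term of the Taylor series of $\varphi$ at $0$, evaluated at $10T$, has standard deviation at most $C(10\pi\log^3T)^j/j!$. Require its real and imaginary parts to be at most $2^{-j-3}/T$. Each requirement with $j\le\log^4T$ has probability at least $e^{-L}$, and the product of the remaining probabilities is at least $\frac12$. By the correlation inequality, $|g_2|\le1/T$ on $[0,10T]$ with probability at least $e^{-L}$.

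On the other hand, \eqref{average} and (G1) give $|\A^3g_2|\le1/T$ on $[0,10T]$ off a rare event. We now use (G2), and apply Lemma \ref{shift} to $g_1$ with $g_2$ fixed. This yields
\[
e^{-L}P((1-\epsilon)t)\le P_b(t)\le CP((1-\epsilon)(t-3)).
\]
Since $F_0$ is increasing, the left inequality with $b=0$ gives the second assertion. As $T$ is arbitrary and $\epsilon t\le L$, the first assertion follows.
\end{proof}

\subsection{The ends of the interval}

We show that the two ends of the interval hardly interact. It is convenient to soften the constraint. Let $v(x)=x_--\arctan x_-$, where $x_-=\max(-x,0)$. This is a $C^2$ function with $|v'|\le1$ and $0\le v''\le1$. For a process $g$ put $V_I=\int_Iv(g(x))\,dx$.

Suppose that $|I|\ge1$ and $0<\delta\le1$. If $\min_Ig\le-\delta$ and $\sup_I|g'|\le1/\delta$, then $V_I\ge\delta^5/96$. Hence
\begin{equation}\label{soft}
1_{\{g>0\on I\}}\le e^{-\delta^{-6}V_I}\le1_{\{g>-\delta\on I\}}+1_{\{\sup_I|g'|>1/\delta\}}+e^{-1/(96\delta)}.
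\end{equation}
With $g=f_b$ and $\delta=T^{-3}$, Lemma \ref{shift} gives
\begin{equation}\label{stiff}
\E e^{-T^{18}V_I}=P_b(|I|)\big(1+O(T^{-2})\big),\qquad1\le|I|\le10T.
\end{equation}

\begin{lemma}\label{decay}
Let $g$ be a continuous Gaussian process on a compact interval $J$, with covariance operator $K$ on the real space $L^2(J)$. Let $w$ be positive and continuous on $J$, and suppose that $K_w=wKw^{-1}$ satisfies
\begin{equation}\label{accretive}
\langle K_wy,y\rangle\ge\|K_wy\|^2-\epsilon\|y\|^2,\qquad y\in L^2(J).
\end{equation}
Let $\mu$ be the probability measure with density proportional to $\exp(-\int_J\lambda(x)v(g(x))\,dx)$. Assume that $0\le\lambda\le\Lambda$, $\Lambda\ge1$ and $\epsilon\Lambda^2\le1/10$. Then, for intervals $I_\pm\subset J$,
\[
|\Cov_\mu(V_{I_-},V_{I_+})|\le2\|w1_{I_-}\|\,\|w^{-1}1_{I_+}\|.
\]
\end{lemma}

\begin{proof}
By approximation, we may assume that $v$ is smooth and that $g=\Sigma\zeta$, where $\zeta$ is a finite-dimensional standard Gaussian vector and $K=\Sigma\Sigma^*$. This changes $\epsilon$ by an arbitrarily small amount. Let $\mathcal L\ge0$ be the operator of the form $\E_\mu|\nabla_\zeta\,\cdot\,|^2$, acting componentwise on vectors. Let $M$ be multiplication by $\lambda v''(g)$. The Helffer--Sj\"ostrand formula \cite{HS} states that
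\[
\Cov_\mu(V_{I_-},V_{I_+})=\E_\mu\langle1_{I_+}v'(g),\Sigma X\rangle,\quad\text{where}\quad(\mathcal L+1+\Sigma^*M\Sigma)X=\Sigma^*\big(1_{I_-}v'(g)\big).
\]

Work in $L^2(\mu;L^2(J))$, and put
\[
U=w\Sigma X,\qquad q=w1_{I_-}v'(g),\qquad y=(\mathcal L+1)^{-1/2}(q-MU).
\]
The operator $M$ commutes with $w$, and $\mathcal L$ commutes with $\Sigma$ and $w$. The equation for $X$ therefore gives $K_wy=(\mathcal L+1)^{1/2}U$. By \eqref{accretive},
\[
\langle q,U\rangle\ge\langle q-MU,U\rangle=\langle K_wy,y\rangle\ge\|U\|^2-\epsilon\|q-MU\|^2\ge\tfrac34\|U\|^2-\tfrac14\|q\|^2.
\]
Thus $\|U\|\le2\|q\|$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We write $\Box_{s,s'}F(t)=F(t+s+s')-F(t+s)-F(t+s')+F(t)$.

\begin{lemma}\label{ends}
\begin{itemize}
\item[(a)] If $T\le t\le6T$ and $0\le s,s'\le2T$, then $\Box_{s,s'}F_{b_T}(t)=O(T^{-2})$.
\item[(b)] If $1\le s\le2$, then $\Box_{s,s}F_0(T)=O(T^{-1/60})$.
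\end{itemize}
\end{lemma}

\begin{proof}
Let $I_-=[-s,0]$, $I_0=[0,t]$ and $I_+=[t,t+s']$, and let $J$ be their union. In (b) we take $t=T$ and $s'=s$. Put
\[
\Xi(\lambda,\lambda')=\E\exp\big(-\lambda V_{I_-}-T^{18}V_{I_0}-\lambda'V_{I_+}\big).
\]
Then $\partial_\lambda\partial_{\lambda'}\log\Xi$ is a covariance of the kind in Lemma \ref{decay}.

(a) Let $b=b_T$ and $w(x)=e^{bx/2}$. On the whole line, $wK_bw^{-1}$ is the Fourier multiplier $m(\xi)=\widehat K_b(\xi+ib/2)$. By \eqref{Kb}, $\Re(1/m)=\coth2\pi H\ge1$, that is, $\Re m\ge|m|^2$. The resulting operator inequality is inherited by the compression to $J$. Since $\max_Jw/\min_Jw\le T^{1000}$, the process $f_b$ satisfies \eqref{accretive} with a negligible $\epsilon$. Lemma \ref{decay} bounds the covariance by $CTe^{-bT/2}=CT^{-99}$. Integrate over $0\le\lambda,\lambda'\le T^{18}$ and use \eqref{stiff}.

(b) We first verify \eqref{accretive} for $f$, with a negligible $\epsilon$ and
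\[
w(x)=\Big(\frac{x+\sqrt T}{T+\sqrt T-x}\Big)^{1/4},\qquad x\in J^*=(-\sqrt T,T+\sqrt T).
\]
Let $\Pi_a$ be the projection of $L^2(\R)$ onto the frequencies above $a$. Under the unitary change of variable given by $w=e^{u/2}$, the compression of $\Pi_0$ to $J^*$ becomes convolution with $i/(2\pi\sinh(u+i0))$. By \eqref{szego}, its multiplier is $(1+e^{-\pi\eta})^{-1}$. Conjugation by $w$ turns this into $m=(1-ie^{-\pi\eta})^{-1}$, and $\Re m=|m|^2$.

Let $y\in L^2(J)$ be real, and put $q=w\Pi_\pi(y/w)$. As $\Pi_\pi$ is a modulation of $\Pi_0$, we obtain $\Re\langle q,y\rangle=\int_{J^*}|q|^2$. Moreover, $y-K_wy=2\Re q$ on $J$. Take a cutoff $1_J\le\chi\le1_{J^*}$ that is smooth at scale $\sqrt T$ and vanishes within $\sqrt T/2$ of the ends of $J^*$. Then
\[
\|y-K_wy\|^2\le2\int_{J^*}|q|^2+2\Big|\int\chi w^2\,\big(\Pi_\pi(y/w)\big)^2\Big|.
\]
The square in the last integral has its spectrum in $[2\pi,\infty)$, where the Fourier transform of $\chi w^2$ is negligible. Hence $\|y-K_wy\|^2\le\langle y-K_wy,y\rangle+\epsilon\|y\|^2$, which is \eqref{accretive}.

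Lemma \ref{decay} now bounds the covariance by $CT^{-1/4}$. We integrate over $0\le\lambda,\lambda'\le\delta^{-6}$, with $\delta=T^{-1/52}$, and obtain $O(T^{-1/52})$. It remains to prove that, for $\lambda,\lambda'\in\{0,\delta^{-6}\}$,
\begin{equation}\label{Xi}
\Xi(\lambda,\lambda')=P(|I|)\big(1+O(T^{-1/60})\big),
\end{equation}
where $I$ is the union of the intervals that carry a nonzero coefficient. The lower bound is clear.

Fix a Schwartz function $h_1\ge0$ with spectrum in $[-\pi,\pi]$ and $h_1\ge1$ on $[-2,2]$. Let $X_0$ be the Gaussian variable with $h_{X_0}=h_1+h_1(\cdot-T)$. Let $X$ be either $X_0$ or $\pm f'(x)$ with $x\in I_-\cup I_+$. Then $\E X^2\le C$. By \eqref{average}, we also have $|\A^kh_X|\le C_k\ell^{-k}$ on $[\ell,T-\ell]$. Lemma \ref{shift}(b) on this interval, with $k=1000$, and Lemma \ref{rough} give
\begin{equation}\label{local}
\E[e^X;\,f>-T^{-3}\on I_0]\le e^{L\ell}P(T+4).
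\end{equation}

Apply \eqref{soft} to each factor of $\Xi$. Since $1/\delta$ is much larger than $L\ell$, it follows from \eqref{local} and (G1) that the second and third terms of \eqref{soft} contribute a negligible multiple of $P(T+4)$. The first terms contribute at most
\begin{align*}
\P(f+\delta h_{X_0}>-T^{-3}\on I)&\le\E[e^{\delta X_0};\,f>-T^{-3}\on I]\\
&\le\P(f>-T^{-3}\on I)^{1-\delta}\big(e^{L\ell}P(T+4)\big)^\delta,
\end{align*}
by H\"older's inequality and \eqref{local}. This is at most $P(|I|)(1+O(L\ell\delta))$, and \eqref{Xi} follows.
\end{proof}

\begin{lemma}\label{linear}
For $T\le t\le10T$ and $|s|\le T/2$,
\[
F_b(t)=\theta t+O(L),\qquad F_0(t+s)=F_0(t)+\theta s+O\big((1+|s|)T^{-1/200}\big).
\]
\end{lemma}

\begin{proof}
By Lemmas \ref{rough} and \ref{ends}(a), both $\Box_{T,T}F_0(T)$ and $\Box_{T,T}F_0(2T)$ are $O(L)$. So $d(T)=F_0(2T)-F_0(T)-\theta T$ satisfies $d(2T)=2d(T)+O(L)$. By \eqref{theta}, $d(T)=o(T)$, and hence $d(T)=O(L)$. Summing over dyadic scales gives the first assertion for $b=0$, and Lemma \ref{rough} gives it for all $b$.

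Let $1\le s\le2$, and consider the first $\lceil T^{1/120}\rceil$ increments of $F_0(x)-\theta x$ along $t,t+s,t+2s,\dots$. Their sum is $O(L)$. By Lemma \ref{ends}(b), they differ from one another by $O(T^{-1/120})$. Each is therefore $O(LT^{-1/120})$. A general $s$ is reached by $O(1+|s|)$ such steps, forwards or backwards.
\end{proof}

\subsection{Conditioning on complex zeros}

Let $b>0$. Using a standard complex white noise $\mathcal Z$, we realise $f_b$ together with a Gaussian analytic function $\psi$ on $\St$:
\[
\psi(z)=\int_{\R}e^{iz\eta}\sqrt{\frac{n(\eta)}{2\pi}}\,d\mathcal Z(\eta),\qquad f_b(x)=2\Re\int_{-\infty}^\pi e^{ix(\eta-\pi)}\sqrt{\frac{n(\eta)}{2\pi}}\,d\mathcal Z(\eta).
\]
The covariance of $\psi$ is $S$. To each $k$ in the Hardy space $H^2(\St)$ corresponds a complex Gaussian variable $\langle\psi,k\rangle$, with
\begin{equation}\label{cross}
\E\big[\psi(z)\overline{\langle\psi,k\rangle}\big]=k(z),\qquad\E\big[f_b(x)\overline{\langle\psi,k\rangle}\big]=e^{-i\pi x}(k-\Pi_\pi k)(x).
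\end{equation}
We write $k_z=S(\cdot,z)/\sqrt{S(z,z)}$ and $\psi^\sharp(z)=\psi(z)/\sqrt{S(z,z)}=\langle\psi,k_z\rangle$.

Put $R=T^{0.99}$. Take one point $z_1$, or two distinct points $z_1,z_2$, in $\St$ with $\Im z_j\ge100R$. All estimates below are uniform in these points. Let
\[
B=\prod_jB_j,\qquad B_j(z)=\frac{\sinh b(z-z_j)}{\sinh b(z-\bar z_j)},
\]
be the corresponding Blaschke product. The functions $e_1=k_{z_1}$ and (for two points) $e_2=B_1k_{z_2}$ form an orthonormal basis of $H^2\ominus BH^2$. Thus
\[
\psi=B\psi_1+\sum_j\zeta_je_j,
\]
where $\psi_1$ has the law of $\psi$, and $\zeta=(\zeta_j)$ is an independent standard complex Gaussian vector. Conditioning on $\psi(z_j)=0$ for all $j$ means conditioning on $\zeta=0$.

Since $|\sinh w|\ge c|w|$ for $|\Im w|\le3\pi/4$, in the strip $|\Im z|\le50R$ we have
\[
\Big|\frac{B_j'(z)}{B_j(z)}\Big|\le\frac{C\Im z_j}{|z-\bar z_j|^2},\qquad|k_{z_j}(z)|\le\frac{C\sqrt{\Im z_j}}{|z-\bar z_j|}.
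\]
So a branch of $\log B$ is bounded there. The functions $k_{z_j}$, also when multiplied by bounded powers of the $B_i$, are $O(R^{-1/2})$ and have bounded $L^2$ norms on horizontal lines. Their Fourier transforms are therefore negligible outside $[-1,1]$, in $L^1$ and in $L^2$, and the term $\Pi_\pi k$ in \eqref{cross} is negligible for them. By Cauchy's estimates, each derivative gains a factor $1/R$ in a narrower strip.

In particular, Lemma \ref{shift}(b) with $k=1$ applies to $X=\pm2\Re\psi^\sharp(z_j)$ and $X=\pm2\Im\psi^\sharp(z_j)$, for which $|\A h_X|\le CR^{-3/2}$. Together with Lemma \ref{rough}, it gives
\begin{equation}\label{moment}
\E\big[e^{|\psi^\sharp(z_j)|};\,f_b>-1/T\on I\big]\le e^LP_b(|I|),\qquad T+1\le|I|\le10T.
\end{equation}

Define
\[
\Psi(z)=z+\frac i\pi\log B(z),\qquad\sigma(z)=e^{-i\pi\Psi(z)}=e^{-i\pi z}B(z).
\]
On $\R$ we have $\Psi(x)=x-\frac1\pi\arg B(x)$, an increasing diffeomorphism. Its inverse $\Phi$ is analytic in $|\Im z|\le5R$, and there $\Phi(z)-z=O(1)$ and $\Phi'(z)-1=O(1/R)$.

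Finally, let $\Ob(\psi)=1$ in the case of one point, and $\Ob(\psi)=\overline{\psi^\sharp(z_1)}\psi^\sharp(z_2)$ in the case of two.

\begin{lemma}\label{gauge}
Let $I$ be an interval with $3T/2\le|I|\le9T$, and let $I'=\Psi(I)$. Then
\begin{gather}
\E[\Ob(\psi_1);\,f_b>0\on I\mid\zeta=0]=\E[\Ob(\psi);\,f_b>0\on I']+O(T^{-1/10})P_b(|I'|),\label{gauge1}\\
\P(f_b>0\on I\mid\zeta)\le Ce^{|\zeta|^2/4}P_b(|I'|-1).\label{gauge2}
\end{gather}
\end{lemma}

\begin{proof}
We represent the conditioned process by white noise, change the variable, and then estimate the error on the event of positivity. In this proof $\approx$ means equality up to a negligible error.

\emph{The representation.} By Gaussian regression and \eqref{cross}, $f_b=f^B+h_\zeta$, where $(f^B,\psi_1)$ is independent of $\zeta$, and
\[
h_\zeta(x)\approx2\Re\Big(e^{-i\pi x}\sum_j\zeta_je_j(x)\Big)\qquad\text{for }|\zeta|\le T.
\]
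We have $\sum_je_j(x)\overline{e_j(y)}=(1-B(x)\overline{B(y)})S(x,y)$ and $\psi_1^\sharp(z_j)=\langle\psi,Bk_{z_j}\rangle$. It follows that
\begin{equation}\label{covs}
\begin{gathered}
\E[f^B(x)f^B(y)]\approx K^\Psi(x,y):=2\Re\big(\sigma(x)\overline{\sigma(y)}S(x,y)\big),\\
\E\big[f^B(x)\overline{\psi_1^\sharp(z_j)}\big]\approx\sigma(x)k_{z_j}(x).
\end{gathered}
\end{equation}
Let $\beta$ be a real white noise. Let $\gamma$ be an independent, circularly symmetric, stationary complex Gaussian function with spectral density $n(1-n)$. It is analytic in $|\Im z|<H$. Put
\[
g^\Psi(x)=\int K^\Psi(x,y)\,d\beta(y)+2\Re\big(\sigma(x)\gamma(x)\big),\qquad\phi_j^\Psi=\int\overline{\sigma k_{z_j}}\,d\beta+\frac{\gamma(z_j)}{\sqrt{S(z_j,z_j)}}.
\]
We claim that $(g^\Psi,\phi_j^\Psi)$ has the covariances of $(f^B,\psi_1^\sharp(z_j))$, up to negligible errors.

Let $N$ be the Fourier multiplier $n$. Put $Q=\sigma(1-N)\bar\sigma$, so that its complex conjugate is $\bar Q=\bar\sigma N\sigma$. As operators, $K^\Psi=1-Q-\bar Q$. The covariance operator of $g^\Psi$ is thus
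\[
(1-Q-\bar Q)^2+Q(1-Q)+\bar Q(1-\bar Q)=K^\Psi+Q\bar Q+\bar QQ.
\]
Now $\bar\sigma^2=e^{2\pi ix}B^{-2}$, and $B^{-2}$ is uniformly within a negligible distance of a function with spectrum in $[-1,1]$. Hence $(1-N)\bar\sigma^2N$, and with it $Q\bar Q$ and $\bar QQ$, has negligible norm. The kernels being compared are uniformly Lipschitz, so their difference is also negligible pointwise. Next,
\[
\E\big[g^\Psi\overline{\phi_j^\Psi}\big]=K^\Psi(\sigma k_{z_j})+\sigma(1-N)k_{z_j}=\sigma k_{z_j}-\bar\sigma N(\sigma^2k_{z_j})\approx\sigma k_{z_j}.
\]
The covariances $\E[\phi_i^\Psi\overline{\phi_j^\Psi}]$ are exactly right, because $n^2+n(1-n)=n$. Finally, $\E[\phi_i^\Psi\phi_j^\Psi]$ is the conjugate of $\int\sigma^2k_{z_i}k_{z_j}\approx0$. This proves the claim.

\emph{The change of variable.} Define a white noise $\beta_0$ by
\[
\int u\,d\beta=\int\sqrt{\Phi'}\,(u\circ\Phi)\,d\beta_0,\qquad u\in L^2(\R).
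\]
Let $(g,\phi_j)$ be given by the same formulas as $(g^\Psi,\phi_j^\Psi)$, with $e^{-i\pi x}$ in place of $\sigma$, with $\beta_0$ in place of $\beta$, and with the same $\gamma$. By the computation above, it has the covariances of $(f_b,\psi^\sharp(z_j))$ up to negligible errors. The process $g$ is stationary and satisfies the hypothesis of Lemma \ref{shift}. Using (G2), we couple $(f^B,\psi_1^\sharp(z_j))$ to $(g^\Psi,\phi_j^\Psi)$, and a copy of $(f_b,\psi^\sharp(z_j))$ to $(g,\phi_j)$.

The difference $Y=\sqrt{\Phi'}\,(g^\Psi\circ\Phi)-g$ is
\[
Y(x)=2\Re\Big[e^{-i\pi x}\Big(\int e^{i\pi y}\kappa(x,y)\,d\beta_0(y)+\sqrt{\Phi'(x)}\,\gamma(\Phi(x))-\gamma(x)\Big)\Big],
\]
where
\[
\kappa(x,y)=\frac{ib}{2\pi}\bigg(\frac{\sqrt{\Phi'(x)\Phi'(y)}}{\sinh b(\Phi(x)-\Phi(y))}-\frac1{\sinh b(x-y)}\bigg).
\]
For real $x$, the function $\kappa(x,\cdot)$ is analytic in $|\Im y|\le5R$, since the poles at $y=x$ cancel. It is $O(R^{-1}|x-y|^{-1})$ for $|x-y|\ge R$. The maximum principle and Cauchy's estimates then give, for real $y$,
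\[
|\kappa(x,y)|+R\,|\partial_y\kappa(x,y)|\le\frac{C}{R(R+|x-y|)}.
\]
Also $\E|\gamma|^2\le Cb$ and $\E|\gamma'|^2\le Cb^3$ on $\R$, and $b\le1/R$. Thus $\Var Y(x)\le CR^{-3}$. In the same way $\E|\phi_j^\Psi-\phi_j|^2\le CR^{-2}$. Off a rare event, therefore,
\begin{equation}\label{crude}
\sup_{I'}|Y|\le\tfrac12T^{-0.9},\qquad|\phi_j^\Psi-\phi_j|\le T^{-0.4}.
\end{equation}

\emph{The error on the event of positivity.} We need to improve the first bound in \eqref{crude}. Let $X=\pm R^{3/2}Y(x)$, so that $\E X^2\le C$, and form $h_X$ with respect to $g$. Since $\A$ commutes with convolution by $K_b$, and $\|K_b\|_2\le1$, formula \eqref{average} gives
\[
|\A h_X|\le CR^{3/2}\|\partial_y\kappa(x,\cdot)\|_2+Cb^{3/2}\le C/R.
\]
Suppose that $|\zeta|\le T^{0.58}$, and put $h=\sqrt{\Phi'}\,(h_\zeta\circ\Phi)$. Up to a negligible error, $h$ is $2\Re(e^{-i\pi x}\sqrt{\Phi'}\sum_j\zeta_j(e_j/B)\circ\Phi)$. Hence $|\A h|\le C|\zeta|R^{-3/2}\le T^{-0.9}$. Lemmas \ref{shift}(b) and \ref{rough} now yield
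\[
\E[e^X;\,g+h>-T^{-0.9}\on I']\le\exp(CT^{0.1})P_b(|I'|).
\]
As $R^{3/2}T^{-5/4}=T^{0.235}$, Chebyshev's inequality and (G1) give
\[
\P\Big(g+h>-T^{-0.9}\on I',\ \sup_{I'}|Y|>T^{-5/4}\Big)\le\exp(-T^{0.2})P_b(|I'|).
\]
Combine this with \eqref{crude}. Outside an exceptional event of probability $O(\exp(-T^{0.2}))P_b(|I'|)$,
\begin{equation}\label{sandwich}
\{g+h>2T^{-5/4}\on I'\}\subset\{f^B+h_\zeta>0\on I\}\subset\{g+h>-2T^{-5/4}\on I'\}.
\end{equation}

The second inclusion and Lemma \ref{shift}(b) prove \eqref{gauge2} for $|\zeta|\le T^{0.58}$. For larger $|\zeta|$, the right side of \eqref{gauge2} exceeds $1$.

Now take $\zeta=0$. By \eqref{sandwich} and Lemma \ref{shift}(a), the two positivity events in \eqref{gauge1} differ, under our coupling, by an event of probability $O(T^{-1/4})P_b(|I'|)$. Both versions of $\Ob$ are at most $T^{1.2}$ off a rare event, so the exceptional events contribute a negligible multiple of $P_b(|I'|)$. By \eqref{moment}, so does the event that some $|\psi^\sharp(z_j)|$ exceeds $T^{0.05}$. On what remains, the two versions of $\Ob$ are $O(T^{0.1})$, and by \eqref{crude} they differ by $O(T^{-0.35})$. This proves \eqref{gauge1}.
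\end{proof}

\subsection{The conditional variance}

The map $\Psi$ moves the endpoints of $I$ by bounded amounts. To absorb this, we average over the endpoints. For $2T\le t\le6T$ put
\[
W=\iint_{|s|,|s'|\le\ell^2}e^{\theta(s+s')-(|s|+|s'|)/\ell}\,1_{\{f_b>0\on[-s,t+s']\}}\,ds\,ds',\qquad p=p(b,t)=\E W.
\]
From now on, $\mu$ is the probability measure with density $W/p$. Let
\begin{equation}\label{omega}
\omega(x+iy)=\frac b\pi\int_0^t\frac{\sin2by}{\cosh2b(x-u)-\cos2by}\,du
\end{equation}
be the harmonic measure of $[0,t]$ in $\St$. The argument of $B_j$ increases by $2\pi\omega(z_j)$ along $[0,t]$.

Write $\Psi([-s,t+s'])=[-\tilde s,t+\tilde s']$. The map $(s,s')\mapsto(\tilde s,\tilde s')$ moves points by $O(1)$, has Jacobian $1+O(1/R)$, and satisfies
\[
\tilde s+\tilde s'=s+s'-2\sum_j\omega(z_j)+O(\ell^2/R).
\]
By Lemma \ref{linear}, the expectation of the integrand in $W$ is $\exp(-\theta t-(|s|+|s'|)/\ell+O(L))$. Moving the boundary of the square by $O(1)$ therefore changes $p$ by a negligible fraction. By \eqref{moment}, we also have $\E[|\Ob(\psi)|;\,f_b>0\on I']\le LP_b(|I'|)$. We integrate the estimates of Lemma \ref{gauge} and change variables to obtain
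\begin{gather}
p^{-1}\E[W\Ob(\psi_1)\mid\zeta=0]=e^{2\theta\sum_j\omega(z_j)}\,\E_\mu\Ob(\psi)+O(L/\ell),\label{palm1}\\
p^{-1}\E[W\mid\zeta]\le Ce^{|\zeta|^2/4}.\label{palm2}
\end{gather}

\begin{lemma}\label{variance}
Uniformly for $H/2\le\Im z<H$,
\[
\E_\mu|\psi^\sharp(z)|^2=e^{-2\theta\omega(z)}+O(L/\ell).
\]
\end{lemma}

\begin{proof}
Let $\tau$ map the unit disc $\D$ conformally onto $\St$, with $\tau(0)=z$. Then $u=\sqrt{2\pi\tau'}\,(\psi\circ\tau)$ has covariance $(1-a\bar a')^{-1}$, and $|u(0)|=|\psi^\sharp(z)|$. Let $D$ be analytic in $\D$ with $\log|D|=\theta\,\omega\circ\tau$, so that $1\le|D|\le e^\theta$.

Let $0\le\chi\le1$ be a smooth radial function that equals $1$ for $|a|\le1-2/\ell$, vanishes for $|a|\ge1-1/\ell$, and has $|\nabla\chi|\le C\ell$. On its support, Harnack's inequality gives $\Im\tau\ge H/(4\ell)\ge100R$. So \eqref{palm1} and \eqref{palm2} apply to the images of these points.

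The zeros of $u$ are almost surely simple. Consider the random element of $H^2(\D)$ given by
\[
X(w)=\sum_{u(a)=0}\frac{\chi(a)}{D(a)u'(a)(1-aw)}=-\frac1\pi\int\frac{\bar\partial\chi(a)}{D(a)u(a)(1-aw)}\,dm(a).
\]
Here $m$ is planar Lebesgue measure, and the second equality is the Cauchy--Green formula. The functions $(1-aw)^{-1}$ and $(1-a'w)^{-1}$ have inner product $(1-a\bar a')^{-1}$. We compute $\E_\mu\|X\|^2$ from each of the two expressions.

First, use the integral. For the points $\tau(a)$ and $\tau(a')$, we have
\[
|u(a)|=\frac{|\zeta_1|}{\sqrt{1-|a|^2}},\qquad|u(a')|=\frac{|c\zeta_1+c'\zeta_2|}{\sqrt{1-|a'|^2}},\qquad|c'|=\frac{|a-a'|}{|1-a\bar a'|},
\]
with $c$ and $c'$ deterministic. By \eqref{palm2}, the density of $\zeta$ under $\mu$ is at most $Ce^{-3|\zeta|^2/4}$. Integrating first in $\zeta_2$, we find that $\E_\mu|u(a)u(a')|^{-1}\le C/(\ell|c'|)$ on the annulus $\Omega=\{1-2/\ell\le|a|\le1-1/\ell\}$. Hence
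\begin{equation}\label{small}
\E_\mu\|X\|^2\le C\ell\iint_{\Omega\times\Omega}\frac{dm(a)\,dm(a')}{|a-a'|}\le\frac{C\log\ell}{\ell}.
\end{equation}

Second, expand the square of the sum. We apply the weighted Kac--Rice formula \cite[Chapter 6]{AW} to the diagonal and to the off-diagonal terms. It replaces a sum over distinct zeros by an integral, in which the summand is multiplied by $\prod|u'|^2$, conditioned on the vanishing of $u$ at the points, and weighted by the density of these values at $0$. The densities for one and for two points are
\[
\frac{1-|a|^2}\pi\qquad\text{and}\qquad\frac{(1-|a|^2)(1-|a'|^2)|1-a\bar a'|^2}{\pi^2|a-a'|^2}.
\]
Given $u(a)=u(a')=0$, we have $u=(B\circ\tau)u_1$, where $u_1=\sqrt{2\pi\tau'}\,(\psi_1\circ\tau)$. Differentiating the Blaschke product gives
\[
\overline{u'(a)}u'(a')=-\frac{|a-a'|^2\;\overline{u_1(a)}u_1(a')}{(1-|a|^2)(1-|a'|^2)(1-\bar aa')^2}.
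\]
It follows that
\begin{multline*}
\E_\mu\|X\|^2=\frac1\pi\int\frac{\chi(a)^2}{|D(a)|^2}\,\frac{\E[W\mid u(a)=0]}{p}\,dm(a)\\
-\frac1{\pi^2}\iint\frac{\chi(a)\chi(a')}{(1-\bar aa')D(a)\overline{D(a')}}\,\frac{\E[W\overline{u_1(a)}u_1(a')\mid u(a)=u(a')=0]}{p}\,dm(a)\,dm(a').
\end{multline*}
We insert \eqref{palm1}, noting that $|1-\bar aa'|^{-1}(1-|a|)^{-1/2}(1-|a'|)^{-1/2}$ is integrable on $\D\times\D$. This gives
\[
\E_\mu\|X\|^2=\frac1\pi\int\chi^2\,dm-\frac1{\pi^2}\iint\chi(a)\chi(a')\frac{\E_\mu\big[\overline{(Du)(a)}\,(Du)(a')\big]}{1-\bar aa'}\,dm(a)\,dm(a')+O(L/\ell).
\]
The last fraction is anti-analytic in $a$ and analytic in $a'$. By the mean value property, the double integral equals $(\int\chi\,dm)^2|D(0)|^2\,\E_\mu|u(0)|^2$. Both $\int\chi\,dm$ and $\int\chi^2\,dm$ are $\pi+O(1/\ell)$. Comparing with \eqref{small}, we conclude that $|D(0)|^2\,\E_\mu|u(0)|^2=1+O(L/\ell)$.
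\end{proof}

\subsection{The dependence on $b$}

\begin{lemma}\label{flow}
For $2T\le t\le6T$,
\[
\log p(b_T,t)=\log p(0,t)-\frac{\theta^2}{\pi^2}\log\frac{\sinh b_Tt}{b_Tt}+O(L/\ell).
\]
\end{lemma}

\begin{proof}
Let $\tilde W\ge W$ be obtained by replacing the indicator in $W$ with $\exp(-T^{18}V_{[-s,t+s']})$. Define $\tilde p$ and $\tilde\mu$ accordingly. By \eqref{stiff}, $\tilde p=p(1+O(T^{-2}))$. Since $|\psi^\sharp(z)|^2\le T^{1.2}$ off a rare event, Lemma \ref{variance} holds also for $\tilde\mu$.

Regard $\tilde W$ as a function of the path $f_b$, and let $\nu$ be the expectation of its second derivative, divided by $\tilde p$. This is a symmetric signed measure on $[-\ell^2,t+\ell^2]^2$, of total variation at most $T^{40}$. Put $\Gamma(\xi)=\iint e^{i\xi(x-x')}\,d\nu(x,x')$. Gaussian integration by parts gives the two identities
\begin{gather}
\partial_H\log\tilde p=\frac1{2\pi}\int_{-\infty}^\pi\partial_Hn(\eta)\,\Gamma(\eta-\pi)\,d\eta,\label{heat}\\
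\E_{\tilde\mu}|\psi(z)|^2-S(z,z)=\iint c_z(x)\overline{c_z(x')}\,d\nu(x,x'),\label{stein}
\end{gather}
where $c_z(x)=\E[f_b(x)\overline{\psi(z)}]$. Integrate \eqref{stein} over the line $\Im z=y$, and call the result $U(y)$. By Plancherel's theorem,
\[
U(y)=\frac1{2\pi}\int_{-\infty}^\pi e^{-2\eta y}n(\eta)^2\,\Gamma(\eta-\pi)\,d\eta.
\]
This function is analytic and $O(T^{40})$ in the disc $|y-H|\le H/2$. Since $\partial_Hn=2\eta e^{-2H\eta}n^2$, identity \eqref{heat} reads
\begin{equation}\label{derivative}
\partial_H\log\tilde p=-U'(H).
\end{equation}

We have $S(z,z)=b/(2\pi\sin2by)$. In view of Lemma \ref{variance}, we compare $U$ with
\[
U_0(y)=\frac b{2\pi\sin2by}\int_\R\big(e^{-2\theta\omega(x+iy)}-1\big)\,dx.
\]
In the same disc $\Re\cos2by\le0$. Formula \eqref{omega} then shows that $U_0$ is analytic and $O(L)$ there.

Let $H/2\le y<H$. The points with $\dist(\Re z,[0,t])\ge H\log^2T$ contribute negligibly to $U(y)$ and $U_0(y)$. For $U_0$ this follows from \eqref{omega}. For $U$ it follows from \eqref{stein}, because $c_z(x)$ differs from $e^{-i\pi x}S(x,z)$ by a function of $\Re z$ with negligible $L^2$ norm. The remaining points fill an interval of length at most $LH$, and $S(z,z)\le C/(H-y)$. By Lemma \ref{variance}, the function
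\[
\Delta(y)=\frac{H-y}H\big(U(y)-U_0(y)\big)
\]
is therefore $O(L/\ell)$ on $[H/2,H]$.

On $[3H/4,H]$, the function $\Delta$ differs negligibly from its Taylor polynomial at $H$ of degree $\lceil\log^2T\rceil$. Markov's inequality for the derivative of a polynomial, applied twice, gives $H^2\Delta''(H)=O(L/\ell)$. That is,
\begin{equation}\label{compare}
U'(H)=U_0'(H)+O\big(L/(\ell H)\big).
\end{equation}

To find $U_0'(H)$, put $y=H-\epsilon$ in \eqref{omega}. As $\epsilon\to0$,
\[
\omega(x+iy)=\epsilon q(x)+O(\epsilon^3),\qquad q(x)=\frac b\pi\big(\tanh bx-\tanh b(x-t)\big).
\]
Also $b/(2\pi\sin2by)=(1+O(\epsilon^2))/(4\pi\epsilon)$. Hence
\[
-U_0'(H)=\frac{\theta^2}{2\pi}\int_\R q^2=\frac{2\theta^2b}{\pi^3}\,(bt\coth bt-1).
\]
Since $dH/db=-\pi/(2b^2)$, equations \eqref{derivative} and \eqref{compare} give
\[
\partial_b\log\tilde p=-\frac{\theta^2}{\pi^2}\,\partial_b\log\frac{\sinh bt}{bt}+O\Big(\frac L{\ell b}\Big).
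\]
We integrate this from $b_0=\exp(-\log^2T)$ to $b_T$. The covariances of $f_{b_0}$ and $f$ differ negligibly, so (G2) and Lemma \ref{shift}(a) give $p(b_0,t)=p(0,t)(1+O(T^{-8}))$. The lemma follows.
\end{proof}

\subsection{The conclusion}

We first remove the averaging. For $2T\le t\le6T$, Lemma \ref{linear} and Lemma \ref{ends}(a) give, respectively,
\[
\log p(0,t)=-F_0(t)+c_T+O(1/\ell),\qquad\log p(b_T,t)=-F_{b_T}(t)+c_T'+O(T^{-2}),
\]
where $c_T$ and $c_T'$ do not depend on $t$. Put
\[
E(t)=F_0(t)-\theta t-\frac{\theta^2}{\pi^2}\log t.
\]
We have $\log\sinh b_Tt=b_Tt-\log2+O(T^{-2})$. So Lemma \ref{flow} says that, on $[2T,6T]$, the difference $E-F_{b_T}$ is an affine function up to an error $O(L/\ell)$. By Lemma \ref{ends}(a), $\Box_{s,2T}E(2T)=O(L/\ell)$ for $0\le s\le2T$. As $T$ is arbitrary, this means that, with $c=1/2000$,
\[
E(t+s)-E(t)=E(2t+s)-E(2t)+O(t^{-c}),\qquad0\le s\le t.
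\]

Iterate this relation with $s$ fixed. By Lemma \ref{linear}, $E(2^jt+s)-E(2^jt)\to0$ as $j\to\infty$. Hence $E(t+s)-E(t)=O(t^{-c})$ uniformly for $0\le s\le t$. Summing over dyadic scales, we see that $E$ has a finite limit $E_\infty$, and that $E(t)=E_\infty+O(t^{-c})$. In other words,
\[
P(t)=e^{-E_\infty}\,t^{-\theta^2/\pi^2}e^{-\theta t}\big(1+O(t^{-c})\big).
\]
The probability in Theorem \ref{main} is $2P(2r)$, so the proof is complete. \qed

\end{document}
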